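\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ham}{{\rm Ham}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\one}{{\mathbf 1}}

\begin{document}

\title{The Hamiltonian monodromy of aspherical Lagrangians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53D12, 53D40, 57S05}

\begin{abstract}
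We study which diffeomorphisms of a closed orientable aspherical Lagrangian
$L$ extend to Hamiltonian diffeomorphisms of the ambient closed symplectic
manifold. No exactness, monotonicity, unobstructedness or spin condition is
imposed. If $\pi_1L$ has no non-trivial finite conjugacy class, for instance
if $L$ is negatively curved, we show that every such diffeomorphism is
homotopic to the identity. The same holds for tori with vanishing Maslov
class, and no Lagrangian torus has Anosov monodromy. For irreducible
non-Seifert $3$-manifolds this determines the monodromy completely. The proof
extracts the leading term of a relative Seidel element in a group ring, and
does not need Floer homology to be defined.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

Throughout, $(M,\omega)$ is a closed connected symplectic manifold of positive
dimension and $L\subset M$ is a closed connected Lagrangian submanifold. Write
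$\Ham_L(M,\omega)$ for the group of Hamiltonian diffeomorphisms that map $L$
to itself. Hu and Lalonde \cite{HL} attached, in the monotone case, an element
of the Floer homology of $L$ to a Hamiltonian path that ends in this group.
One of their aims was to learn about the third term of the exact sequence
\[
\pi_1\Ham(M,\omega)\to\pi_1(\Ham(M,\omega),\Ham_L(M,\omega))
\to\pi_0\Ham_L(M,\omega)\to 1 .
\]
As they observe, the first invariant of a component of $\Ham_L(M,\omega)$ is
the restriction $f=\varphi|_L$ of one of its elements $\varphi$. Such an $f$
is called a \emph{Hamiltonian monodromy} of $L$. Every diffeomorphism isotopic
to the identity is one. The Lagrangian monodromy problem asks which others
occur.

Hu, Lalonde and Leclercq \cite{HLL} used the relative Seidel morphism to prove
that $f$ acts trivially on $H_*(L;\Z_2)$ when $\omega$ vanishes on
$\pi_2(M,L)$. Under the same hypothesis, Porcelli \cite{Po} obtained
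constraints from generalised homology theories and from the free loop space.
Monotone tori were studied by Yau \cite{Ya} and by
Augustynowicz--Smith--Wornbard \cite{ASW}, and toric fibres by Brendel
\cite{Br}. Loops of Lagrangians that need not be Hamiltonian are considered in
\cite{BCL}. The rigidity results just mentioned depend on controlling the
holomorphic discs on $L$. For a general embedding these discs can obstruct
Floer homology altogether.

In this article we treat all embeddings of all orientable aspherical
manifolds. Put $\Gamma=\pi_1L$. Call an element of a group \emph{virtually
central} if its conjugacy class is finite, that is, if its centraliser has
finite index. A diffeomorphism $f$ of $L$ induces an automorphism $f_*$ of
$\Gamma$, defined up to inner automorphisms. The Maslov index is denoted $\mu$.

\begin{theorem}\label{intro:main}
Let $L\subset(M,\omega)$ be orientable and aspherical, and let $f$ be a
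Hamiltonian monodromy of $L$. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] The automorphism $f_*$ agrees with an inner automorphism on a
subgroup of finite index in $\Gamma$.
\item[(b)] Some virtually central element $g\neq1$ of $\Gamma$ is periodic
under $f_*$, and some $\beta\in\pi_2(M,L)$ has $\mu(\beta)=2$ and
$\omega(\beta)>0$.
\end{enumerate}
\end{theorem}

Alternative (b) can be excluded by the topology of $L$ alone. The conclusion
then holds for every Lagrangian embedding of $L$ in every $M$.

\begin{corollary}\label{intro:centreless}
Let $L$ be orientable and aspherical, and suppose that $1$ is the only
virtually central element of $\Gamma$. Then every Hamiltonian monodromy of $L$
is homotopic to the identity. This applies to orientable $L$ of the following
kinds:
\begin{enumerate}
\item negatively curved manifolds of dimension at least $2$;
\item locally symmetric spaces of non-compact type;
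\item aspherical manifolds with non-zero Euler characteristic;
\item irreducible $3$-manifolds that are not Seifert fibred.
\end{enumerate}
In case {\rm(4)}, a diffeomorphism of $L$ extends to a Hamiltonian
diffeomorphism of $M$ if and only if it is isotopic to the identity.
\end{corollary}

It can also be excluded by the Maslov class. This covers, for example, special
Lagrangian tori in Calabi--Yau manifolds, whether or not they are obstructed.

\begin{corollary}\label{intro:tori}
Let $L$ be orientable and aspherical, and let $f$ be a Hamiltonian monodromy
of $L$.
\begin{enumerate}
\item If no class in $\pi_2(M,L)$ has Maslov index $2$ and positive area, then
$f$ acts trivially on $H_*(L;\Q)$. If moreover $L$ is a torus, then $f$ is
homotopic to the identity.
\item If $L$ is any Lagrangian torus, then some eigenvalue of $f_*$ on
$H_1(L;\C)$ is a root of unity. In particular $f$ is not homotopic to a
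hyperbolic toral automorphism.
\end{enumerate}
\end{corollary}

The hypotheses matter. A single central element allows very large monodromy:
every symplectic $6$-manifold contains Lagrangians $\Sigma\times S^1$, of each
genus at least $2$, whose monodromies include a subgroup of index at most $2$
in the mapping class group of $\Sigma$ (proposition \ref{sharp:flexible}).
Corollary \ref{intro:centreless} also fails without orientability (remark
\ref{sharp:nonorientable}).

Here is the idea of the proof. A Hamiltonian path ending in $\Ham_L(M,\omega)$
sweeps out a Lagrangian mapping torus $N$ over a circle. The relative Seidel
element should count the holomorphic discs on $N$ that wind once around that
circle \cite[\S3.4]{HL}. We record the boundaries of such discs in a group
ring. With these coefficients the cohomology of an aspherical manifold is
concentrated in degree $0$, so all obstructions of positive degree can be
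removed. The first non-scalar term that remains is \emph{central}. If it winds
once around the circle, its centrality gives (a). The main point is to show
that a non-scalar term exists and has small area. For this we multiply $N$ by
a second circle. That creates one obvious family of discs, which then
disappears under a change of almost complex structure.

Several ingredients come from earlier work. Fukaya \cite{Fu1} discovered,
using string topology, that discs of Maslov index $2$ on displaceable
aspherical Lagrangians produce virtually central elements. Irie \cite{Ir}
carried out that programme in $\C^n$. Damian \cite{Da} obtained such results
in the monotone case from Floer homology on the universal cover. Our
intermediate theorem \ref{seidel:discs} is a quantitative statement of this
type in $M\times\C$, proved in a different way. Its area bound is modelled on
that of Cieliebak--Mohnke \cite{CM}, and it is what rules out monodromies of
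finite order. The change of almost complex structure is the passage from a
product torus to a Chekanov torus \cite{EP,Au}. Local systems of infinite rank
appear in \cite{Ab}, and coefficients twisted so as to avoid spin structures
appear in \cite{Re}. The analytic input is the de Rham model of Lagrangian
Floer theory \cite{FOOO1,Fu2,FOOO2}, which rests on Kuranishi structures. We
state what we use in \S\ref{floer:moduli}.

Section \ref{floer} sets up the obstruction theory with group ring
coefficients. Section \ref{seidel} proves theorem \ref{intro:main}, more
generally for Lagrangian concordances. The corollaries and further
consequences for $\Ham_L(M,\omega)$ are in \S\ref{conseq}, and the examples
are in \S\ref{sharp}.

\section{Lagrangian Floer theory with group ring coefficients}\label{floer}

This section concerns an auxiliary closed symplectic manifold $(X,\Omega)$ and
a closed connected Lagrangian $K\subset X$.

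\begin{assumption}\label{floer:assume}
$K$ is oriented and aspherical, and $\dim K\geqslant3$.
\end{assumption}

In particular all Maslov indices are even. We write $\Pi=\pi_1K$, and $[g]$
for the class of $g\in\Pi$ in $H_1(K;\Z)$.

\subsection{The coefficient system}\label{floer:coeff}

Let $F\to K$ be the bundle of oriented frames. Since $\pi_2K=0$, the group
$\widehat\Pi=\pi_1F$ is a central extension of $\Pi$ by the fundamental group
$\{1,\epsilon\}$ of the fibre. The twisted group ring
\[
R=\R[\widehat\Pi]/(\epsilon+1)=\bigoplus_{g\in\Pi}R_g
\]
is a sum of lines with $R_gR_h=R_{gh}$. Conjugation by a non-zero element of
$R_h$ takes $R_g$ to $R_{hgh^{-1}}$. Hence
\begin{equation}\label{floer:support}
\text{the support of a central element of $R$ consists of virtually central
elements.}
\end{equation}

Define a local system $\cE$ on $F$ as follows. Its fibre at $p$ is the real
vector space spanned by the points $\tilde p$ over $p$ in the universal cover
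of $F$, modulo the relations $\epsilon\tilde p=-\tilde p$. Its monodromy
representation is the free $R$-module of rank one. The monodromy of $\cE$
along a fibre of $F\to K$ is $\pm1$. So ${\rm End}_\R(\cE)$ is the pull-back
of a local system of algebras $\cV$ on $K$, with unit section $\one$.

For $\gamma\in H_1(K;\Z)$, let $\cV_\gamma\subset\cV$ consist of the
endomorphisms that send each $\tilde p$ to a combination of points $\tilde q$
for which a path from $\tilde q$ to $\tilde p$ projects to a loop of class
$\gamma$ in $K$. Discarding all other matrix entries is a parallel projection
$\cV\to\cV_\gamma$, so $\cV_\gamma$ is a direct summand of $\cV$.

\begin{lemma}\label{floer:acyclic}
The groups $H^j(K;\cV)$ and $H^j(K;\cV_\gamma)$ vanish for $j>0$. The algebra
$H^0(K;\cV)$ is $R$, acting by deck transformations, and $H^0(K;\cV_\gamma)$
is the sum of the $R_g$ with $[g]=-\gamma$.
\end{lemma}

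{\it Proof:}
Since $K$ is aspherical and $2$ is invertible in $\R$,
\[
H^*(K;\cV)=H^*(\Pi;{\rm End}_\R R)=H^*(\widehat\Pi;{\rm End}_\R R)
={\rm Ext}^*_{\R[\widehat\Pi]}(R,R).
\]
The module $R$ is projective, being the summand of $\R[\widehat\Pi]$ cut out
by the idempotent $(1-\epsilon)/2$. So only degree $0$ survives, where we find
the span of the deck transformations. The claims about $\cV_\gamma$ follow
because it is a direct summand and because a path from $g\tilde p$ to
$\tilde p$ has class $-[g]$.
\qed

\medskip

Let $C$ be the space of differential forms on $[0,1]\times K$ with values in
$\cV$. By this we mean that, locally, an element of $C$ is a \emph{finite} sum
of smooth real forms tensored with parallel sections. No topology on the
fibres of $\cV$ is needed. Define $C_\gamma$ in the same way from
$\cV_\gamma$. These are the sections of fine resolutions of the local systems.
By lemma \ref{floer:acyclic}, every closed form of positive degree in $C$ or
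$C_\gamma$ has a primitive in the same space, and the closed $0$-forms in $C$
are the elements of $R$. We write $x|_i$ for the pull-back of $x\in C$ to
$\{i\}\times K$, $i=0,1$.

\subsection{Moduli spaces and orientations}\label{floer:moduli}

Let $J_s$, $s\in[0,1]$, be a path of $\Omega$-compatible almost complex
structures. For $i=0,1$, let $G_i\subset H_2(X,K;\Z)$ be the monoid generated
by the classes of $J_i$-holomorphic spheres and of $J_i$-holomorphic discs
with boundary on $K$. Let $G$ be the monoid generated by such classes for all
$s$. Fix $E>0$. By Gromov compactness only finitely many elements of $G$ have
area less than $E$, and only $0$ has area $0$. Classes of area at least $E$
are discarded from now on.

Let $\cM_{k+1}(\beta)$ be the space of pairs $(s,u)$, where $u$ is a stable
$J_s$-holomorphic disc of class $\beta$ with cyclically ordered boundary
marked points $z_0,\dots,z_k$. Put $ev_j(s,u)=(s,u(z_j))\in[0,1]\times K$. We
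use the following established results.

\begin{enumerate}
\item[(K1)] The spaces $\cM_{k+1}(\beta)$ carry Kuranishi structures and
continuous families of perturbations for which $ev_0$ is a submersion on the
perturbed zero sets. Along the boundary strata of nodal discs these data are
fibre products. They are compatible with forgetting $z_1,\dots,z_k$. See
\cite[\S\S3, 5, 11]{Fu2}.

\item[(K2)] An oriented framing of $TK$ along the boundary of $u$ orients the
moduli space near $u$. Changing the framing by the non-trivial loop of frames
reverses this orientation. For framings that agree at a node, the orientations
are compatible with gluing, up to universal signs. See
\cite[\S\S8.1, 8.3]{FOOO1}. A spin structure enters the theory only as a way
of choosing these framings.

\item[(K3)] Integration along the fibres of $ev_0$ is defined, and satisfies
Stokes' formula and the composition formula for fibre products. When $K$ is
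spin it follows that the maps
$\pm(ev_0)_!(ev_1^*x_1\wedge\dots\wedge ev_k^*x_k)$, together with the
exterior derivative and the wedge product, make the real forms on
$[0,1]\times K$ a unital filtered $A_\infty$-algebra below area $E$. This is
the pseudo-isotopy of \cite[\S\S7, 8, 11]{Fu2}; see also
\cite[Chapters 21, 22]{FOOO2}.
\end{enumerate}

We now insert the coefficients $\cV$. Given a stable disc $u$, choose an
oriented framing along its boundary, that is, a lift of the boundary to $F$.
The marked points cut the boundary into arcs. Let $P_j$ be the parallel
transport in $\cE$ from $z_{j+1}$ back to $z_j$ along the lifted arc, where
$z_{k+1}=z_0$. For $v_j\in\cV_{u(z_j)}$ set
\[
P_u(v_1,\dots,v_k)=P_0\,v_1\,P_1\,v_2\cdots v_k\,P_k\ \in\ \cV_{u(z_0)} .
\]
This formula also makes sense at the points of a Kuranishi chart, which are
maps of nodal discs with boundary on $K$. It is invariant under homotopy.
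Changing the framing by the non-trivial loop changes the sign of $P_u$, and by
(K2) it also reverses the orientation. So $P$ defines a morphism of local
systems
\[
ev_1^*\cV\otimes\dots\otimes ev_k^*\cV\longrightarrow
ev_0^*\cV\otimes{\rm or}(\cM_{k+1}(\beta))
\]
that does not depend on any framing. For $\beta\neq0$ we may therefore put
\[
\m_{k,\beta}(x_1,\dots,x_k)
=\pm(ev_0)_!\,P(ev_1^*x_1\wedge\dots\wedge ev_k^*x_k),
\]
with the signs of (K3). The integral is computed with a finite partition of
unity, so the result is again a locally finite sum and lies in $C$. As usual
$\m_{1,0}$ is $d$ up to sign, $\m_{2,0}$ is the wedge product up to sign, and
the other $\m_{k,0}$ are zero. On $0$-forms, $\m_{2,0}$ is the product of
$\cV$.

\begin{prop}\label{floer:operations}
The operations $\m_{k,\beta}:C^{\otimes k}\to C$ have the following
properties.
\begin{enumerate}
\item $\m_{k,\beta}$ has degree $2-k-\mu(\beta)$, and it maps
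$C_{\gamma_1}\otimes\dots\otimes C_{\gamma_k}$ to
$C_{\gamma_1+\dots+\gamma_k+\partial\beta}$.
\item For each $\beta$, summing over $\beta'+\beta''=\beta$ and over all
positions of the inner operation,
\[
\sum(-1)^{|x_1|+\dots+|x_i|+i}\,
\m_{k-l+1,\beta'}\big(x_1,\dots,x_i,
\m_{l,\beta''}(x_{i+1},\dots,x_{i+l}),\dots,x_k\big)=0 .
\]
\item $\m_{2,0}(\one,x)=(-1)^{|x|}\m_{2,0}(x,\one)=x$. Every other operation
vanishes when one of its inputs is $\one$.
\item For $i=0,1$, the form $\m_{k,\beta}(x_1,\dots,x_k)|_i$ depends only on
the $x_j|_i$, and it is zero unless $\beta\in G_i$.
\end{enumerate}
\end{prop}

{\it Proof:}
The degree in (1) comes from the dimension formula. The transports $P_j$
together run once backwards around the boundary, which adds $\partial\beta$ to
the class.

Relation (2) is Stokes' formula on $\cM_{k+1}(\beta)$, followed by the
composition formula on its nodal boundary. Using partitions of unity, both can
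be checked on small open sets. There each input is a finite sum of real forms
times parallel sections, and $P$ is constant. At a nodal disc $u=u'\cup u''$,
choose one framing along the whole boundary. It gives framings for $u'$, for
$u''$ and for the nearby smooth discs. By (K2), the resulting orientations
compare exactly as in the spin case. Since parallel transports compose,
\[
P_u(v_1,\dots,v_k)
=P_{u'}\big(v_1,\dots,v_i,P_{u''}(v_{i+1},\dots,v_{i+l}),\dots,v_k\big).
\]
So each local identity is the one for real forms in (K3), multiplied on both
sides by the same element of $\cV$.

For (3), putting $v_j=\one$ in $P_u$ gives the map $P$ of the disc with $z_j$
forgotten. For $\beta\neq0$ the integrand is thus pulled back under a
forgetful map, and its integral vanishes by (K1), as it does for real forms.
The case $\beta=0$ is clear.

Finally, all the $ev_j$ have the same component $s$, and integration along the
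fibres commutes with restriction to $s=i$. The moduli space over $s=i$ is
empty unless $\beta\in G_i$. This gives (4).
\qed

\subsection{The first non-scalar obstruction}\label{floer:obstruction}

We follow the inductive construction of bounding cochains in \cite{FOOO1}.
Write $\m_k=\sum_\beta\m_{k,\beta}e^\beta$. Consider elements
\[
b=\sum_{\beta\in G\setminus\{0\}}b_\beta e^\beta,\qquad
b_\beta\in C_{\partial\beta}\ \text{ of degree }1-\mu(\beta).
\]
All $b_\beta$ have odd degree. Let $\m_k^b$ be the operations obtained by
inserting any number of copies of $b$ before, between and after the $k$
inputs. Only finitely many terms have area less than $E$. These operations
satisfy the $A_\infty$ relations and have unit $\one$. The curvature is
\[
o=\m_0^b=\sum_k\m_k(b,\dots,b)=\sum_{\beta\neq0}o_\beta e^\beta,\qquad
o_\beta\in C_{\partial\beta}\ \text{ of degree }2-\mu(\beta).
\]
We need the relations $\m_1^b(\one)=0$ and, for $x$ of even degree,
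\begin{equation}\label{floer:relations}
\m_1^b(o)=0,\qquad \m_1^b\m_1^b(x)=\m_2^b(x,o)-\m_2^b(o,x).
\end{equation}

\begin{definition}\label{floer:adapted}
Let $0<a\leqslant E$. We say that $b$ is \emph{adapted below $a$} if
\begin{enumerate}
\item[(i)] $b_\beta=0$ when $\Omega(\beta)\geqslant a$;
\item[(ii)] $b_\beta|_i=0$ when $\beta\notin G_i$, for $i=0,1$;
\item[(iii)] $o_\beta\in\R\one$ when $\Omega(\beta)<a$.
\end{enumerate}
\end{definition}

Since $G_i$ is a monoid, (ii) and proposition \ref{floer:operations}(4) imply
\begin{equation}\label{floer:ends}
o_\beta|_i=0\quad\text{whenever }\beta\notin G_i .
\end{equation}

\begin{lemma}\label{floer:step}
Let $b$ be adapted below $a<E$.
\begin{enumerate}
\item If $\Omega(\beta)=a$, then $o_\beta$ is closed.
\item If $\Omega(\beta)=a$ and $\mu(\beta)=2$, then $o_\beta$ is a central
element of $R$.
\item If all the elements in {\rm(2)} lie in $\R\one$, then $b$ can be
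extended to an element adapted below $a'$, where $a'$ is the smallest number
greater than $a$ in $\Omega(G)\cup\{E\}$.
\end{enumerate}
\end{lemma}

{\it Proof:}
Write $o=c\one+o'$, where $c\one$ collects the terms of area less than $a$.
Since $\one$ is a unit, \eqref{floer:relations} remains true with $o'$ in
place of $o$. For $\Omega(\beta)=a$, the coefficient of $e^\beta$ in
$\m_1^b(o')=0$ is $\pm d\,o_\beta$. This proves (1).

For (2), the form $o_\beta$ is closed of degree $0$, so it lies in $R$. Let
$x\in R$. We claim that there is an element of even degree
\[
\tilde x=x+\sum_{0<\Omega(\alpha)<a}x_\alpha e^\alpha
\]
such that $y=\m_1^b(\tilde x)$ has no term of area less than $a$. Start with
$\tilde x=x$, for which $y$ has no term of area $0$. By
\eqref{floer:relations}, $\m_1^b(y)$ never has a term of area less than $a$.
So if the terms of lowest area in $y$ have area less than $a$, their
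coefficients are closed. They have odd degree, so they are exact, and we
remove them by correcting $\tilde x$ at that area. After finitely many steps
the claim follows.

Now take the coefficient of $e^\beta$ in the second equation of
\eqref{floer:relations} for $\tilde x$. It reads
\[
\m_{1,0}(y_\beta)=x\,o_\beta-o_\beta\,x .
\]
The left side is exact and the right side has degree $0$. Both are therefore
zero.

For (3), let $\Omega(\beta)=a$. If $\mu(\beta)>2$, then $o_\beta$ has negative
degree and vanishes. If $\mu(\beta)\leqslant0$, it is closed of degree at
least $2$, so there is $b_\beta\in C_{\partial\beta}$ with
$\m_{1,0}(b_\beta)=-o_\beta$. Suppose that $\beta\notin G_i$. By
\eqref{floer:ends}, $b_\beta|_i$ is closed of odd degree. So it equals
$d\eta_i$ for some form $\eta_i$ on $K$ with values in $\cV_{\partial\beta}$.
Subtract $d(\chi_i\eta_i)$ from $b_\beta$, where $\chi_i(s)$ is $1$ near $s=i$
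and $0$ near the other end. This achieves (ii) at $i$ and changes nothing at
the other end. Adding these terms $b_\beta e^\beta$ to $b$ cancels the
corresponding $o_\beta$ and changes no other term of $o$ of area at most $a$.
\qed

\begin{prop}\label{floer:central}
Let $\beta_0\in G_0$ satisfy $\mu(\beta_0)=2$ and $\partial\beta_0\neq0$.
Suppose that $\beta_0$ is not a sum of two non-zero elements of $G_0$. Suppose
also that the $J_0$-holomorphic discs of class $\beta_0$ are regular, and that
evaluation at one boundary marked point maps their moduli space
diffeomorphically to $K$. Then there are a class $\beta\in G_0\cap G_1$ and a
virtually central element $g\neq1$ of $\Pi$ such that
\[
\mu(\beta)=2,\qquad 0<\Omega(\beta)\leqslant\Omega(\beta_0),\qquad
[g]=\partial\beta .
\]
\end{prop}

{\it Proof:}
Take $E>\Omega(\beta_0)$. For any $b$ satisfying (ii) and with
$b_{\beta_0}=0$, the indecomposability of $\beta_0$ gives
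$o_{\beta_0}|_0=\m_{0,\beta_0}|_0$. The moduli space over $s=0$ is compact,
regular and without boundary. This closed $0$-form is thus independent of the
perturbation and can be computed without one. Its value at a point is, up to
sign, the holonomy of $\cE$ around the unique disc through that point. So it
is a non-zero section of $\cV_{\partial\beta_0}$. As $\partial\beta_0\neq0$,
we conclude that $o_{\beta_0}\notin\R\one$.

The element $b=0$ is adapted below the least positive area in $G$. Apply lemma
\ref{floer:step}(3) repeatedly. By the first paragraph, the process stops at
some $a\leqslant\Omega(\beta_0)$. There we find a class $\beta$ of area $a$
and Maslov index $2$ for which $o_\beta$ is central in $R$ and not scalar. A
non-zero parallel section is non-zero at both ends of $[0,1]\times K$. Hence
$\beta\in G_0\cap G_1$ by \eqref{floer:ends}. Let $g$ be the inverse of a
non-trivial element of the support of $o_\beta$. It has the required
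properties by \eqref{floer:support} and lemma \ref{floer:acyclic}.
\qed

\section{Seidel's construction for aspherical Lagrangians}\label{seidel}

\subsection{Discs in $M\times\C$}\label{seidel:cylinder}

Give $M\times\C$ the form $\omega+dx\wedge dy$. Let $D(A)\subset\C$ be the
open disc of area $A$ centred at $0$, and fix an $\omega$-compatible almost
complex structure $J$ on $M$.

\begin{theorem}\label{seidel:discs}
Let $N\subset M\times D(A)$ be a closed connected orientable aspherical
Lagrangian. Then there is a finite collection of $(J\times i)$-holomorphic
spheres in $M\times\C$ and discs with boundary on $N$ such that
\begin{enumerate}
\item the total Maslov index is $2$ and the total area lies in $(0,A]$;
\item the sum of the boundaries is homologous in $N$ to a virtually central
element $g\neq1$ of $\pi_1N$.
\end{enumerate}
\end{theorem}

{\it Proof:}
Let $S=\partial D(A)$ and $K=N\times S\subset M\times\C^2$. It satisfies
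assumption \ref{floer:assume}. For some $A'<A$, its projection to $\C^2$ lies
in the solid torus $Q=\overline{D(A')}\times S$.

\emph{A Hamiltonian diffeomorphism of $\C^2$.} The set $Q$ is a compact subset
of $U=\{|z_1|<|z_2|\}$. The functions
\[
\zeta=\frac{z_1z_2}{|z_2|},\qquad r=\pi|z_2|^2-\pi|z_1|^2,\qquad
\theta=\frac{\arg z_2}{2\pi}
\]
identify $U$ with $\C\times(0,\infty)\times\R/\Z$. In action-angle coordinates
$(I_j,\theta_j)$ for $z_j$ we have
\[
dI_1\wedge d\theta_1+dI_2\wedge d\theta_2
=dI_1\wedge d(\theta_1+\theta_2)+d(I_2-I_1)\wedge d\theta_2 .
\]
So the symplectic form is the area form of the $\zeta$-plane plus
$dr\wedge d\theta$. Translating $\zeta$ in the real direction is therefore a
Hamiltonian flow on $U$. Cutting off its Hamiltonian, we obtain a compactly
supported symplectomorphism $\psi$ of $\C^2$ with
\begin{equation}\label{seidel:psi}
\psi(Q)\subset\{{\rm Re}(z_1z_2)>0\},\qquad
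\theta\circ\psi=\theta\ \text{ on }Q .
\end{equation}

Let $X=M\times(\C^2/\ell\,\Z[i]^2)$, with $\ell$ so large that $Q$ and the
support of $\psi$ lie in the interior of a fundamental cube. We regard $K$ as
a Lagrangian in $X$ and $\Psi={\rm id}\times\psi$ as a symplectomorphism of
$X$. Join
\[
J_0=J\times i\times i\qquad\text{and}\qquad J_1=\Psi^*J_0
\]
by a path of compatible almost complex structures. For $\beta\in H_2(X,K;\Z)$,
let $\delta(\beta)\in\Z$ be the degree of $\partial\beta$ over the circle $S$.

\emph{Discs for $J_0$.} A $J_0$-holomorphic sphere lies in a slice
$M\times\{pt\}$. A $J_0$-holomorphic disc on $K$ lifts to $M\times\C^2$. There
it is a pair $(u,v)$, where $u$ is a disc on $N$ and $v$ is a holomorphic disc
in $\C$ with boundary on $S$. Its degree $\delta$ is non-negative, and it is
zero only if $v$ is constant. The area of the pair is
${\rm area}(u)+\delta A$.

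Let $\beta_0$ be the class of $\{pt\}\times\overline{D(A)}$. It has Maslov
index $2$, area $A$ and $\delta=1$. By the area formula, any collection of
$J_0$-holomorphic curves of total class $\beta_0$ has exactly one non-constant
member. For that member $u$ is constant and $v$ has degree one. So $\beta_0$
is indecomposable in $G_0$. These discs are regular, since constant discs and
the standard disc in $\C$ are. With one boundary marked point they are
parametrised by $N\times S=K$ through the evaluation map. Thus proposition
\ref{floer:central} applies to $\beta_0$.

\emph{Discs for $J_1$.} Let $w$ be a $J_1$-holomorphic disc on $K$. Then
$\Psi\circ w$ is $J_0$-holomorphic, and it lifts to a disc in $M\times\C^2$
with boundary in $M\times\psi(Q)$. By \eqref{seidel:psi} and the maximum
principle, ${\rm Re}(z_1z_2)>0$ on the whole disc. So $z_2$ has no zero on it,
and $\theta$ has degree zero on its boundary. By the second part of
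\eqref{seidel:psi}, $\delta([w])=0$. Hence $\delta$ vanishes on $G_1$.

\emph{Conclusion.} Take $\beta\in G_0\cap G_1$ and
$g\in\pi_1K=\pi_1N\times\Z$ from proposition \ref{floer:central}. Since
$\beta\in G_1$, we have $\delta(\beta)=0$, and so $g\in\pi_1N$. Since
$\beta\in G_0$, it is a sum of classes of $J_0$-holomorphic spheres and discs
$(u,v)$. The degrees of these discs are non-negative with sum zero, so every
$v$ is constant. The spheres and the discs $u$ form the required collection.
\qed

\subsection{Paths and concordances}\label{seidel:paths}

\begin{definition}\label{seidel:concordance}
Let $f$ be a diffeomorphism of $L$. A \emph{Lagrangian concordance with
monodromy $f$} is a Lagrangian embedding $V:L\times\R\to M\times\C$ such that,
for some $T>0$,
\[
V(x,t)=(x,t)\ \text{ for }t\leqslant0,\qquad
V(x,t)=(f(x),t)\ \text{ for }t\geqslant T,
\]
and $V(L\times[0,T])$ lies over the strip
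$\{0\leqslant{\rm Re}\,z\leqslant T\}$.
\end{definition}

\begin{lemma}\label{seidel:suspension}
Every Hamiltonian monodromy is the monodromy of a Lagrangian concordance. If
$f$ is the monodromy of a concordance of $L\subset M$, then $f\times f$ is the
monodromy of a concordance of $L\times L\subset M\times M$.
\end{lemma}

{\it Proof:}
The first statement is the usual suspension. Let $\varphi_t$ be a Hamiltonian
path from the identity to $\varphi\in\Ham_L(M,\omega)$. Reparametrise it so
that its Hamiltonian $H_t$ vanishes for $t\notin(0,1)$. With the convention
$dH=-\iota_{X_H}\omega$, put
\[
V(x,t)=\big(\varphi_t(x),\ t+iH_t(\varphi_t(x))\big).
\]
The pull-back of the symplectic form vanishes on $TL$. On a pair
$(\partial_t,\xi)$ with $\xi\in TL$ it equals
$\omega(X_{H_t},d\varphi_t\xi)+dH_t(d\varphi_t\xi)=0$.

For the second statement, the product of $V$ with the constant factor $L$, on
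either side, gives concordances with monodromies $f\times{\rm id}$ and
${\rm id}\times f$. Place one after the other.
\qed

\subsection{The mapping torus over a large circle}\label{seidel:torus}

By lemma \ref{seidel:suspension}, theorem \ref{intro:main} is a special case
of the following.

\begin{theorem}\label{seidel:main}
Let $L$ be orientable and aspherical, and let $f$ be the monodromy of a
Lagrangian concordance. Then {\rm(a)} or {\rm(b)} of theorem \ref{intro:main}
holds.
\end{theorem}

{\it Proof:}
Suppose first that $f$ preserves the orientation. Choose $c$ so that the
concordance $V$ lies over $\{|{\rm Im}\,z|<c\}$. Consider the cylinder
\[
Y=\R/(T+1)\Z\times(-c,c),
\]
and let $a$ be its area. The image of $V(L\times[0,T+1])$ in $M\times Y$ is a
closed embedded Lagrangian $N$, diffeomorphic to the mapping torus of $f$. It
is orientable and aspherical.

Choose $A>2a$, and identify $Y$ symplectically with the annulus
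$D(A)\setminus\overline{D(A-a)}$. Now $N\subset M\times D(A)$. The winding
number around $0\in\C$ gives the exact sequence
\[
1\to\Gamma\to\pi_1N\xrightarrow{\ w\ }\Z\to0 .
\]
Conjugation by any element of winding number $1$ acts on $\Gamma$ as
$f_*^{\pm1}$ composed with an inner automorphism.

Apply theorem \ref{seidel:discs}. Let $u_1,\dots,u_m$ be the discs it
provides, and let $w_j$ be the winding number of $\partial u_j$. The
$\C$-component of $u_j$ is holomorphic and has boundary in the annulus. So it
takes every value in $D(A-a)$ exactly $w_j$ times. The $M$-component has
non-negative area. Hence $w_j\geqslant0$ and
\[
A\ \geqslant\ \sum_j{\rm area}(u_j)\ \geqslant\ (A-a)\sum_jw_j .
\]
Since $A-a>A/2$, the virtually central element $g$ has $w(g)=\sum_jw_j$ equal
to $0$ or $1$.

If $w(g)=1$, the centraliser of $g$ meets $\Gamma$ in a subgroup of finite
index. Conjugation by $g$ and by $g^{-1}$ is the identity on this subgroup,
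and one of the two is $f_*$ composed with an inner automorphism. This is (a).

If $w(g)=0$, then $g$ is a non-trivial element of $\Gamma$ whose conjugacy
class in $\pi_1N$ is finite. So it is virtually central in $\Gamma$ and
periodic under $f_*$. Also, every $w_j$ is zero. Choose a point $z_*$ of the
annulus near which $N$ is the product of $L$ and an arc. Each $\partial u_j$
can be homotoped in $N$ into $L\times\{z_*\}$. After that, the $\C$-component
of the disc can be contracted to $z_*$ relative to the boundary. These
homotopies preserve area and Maslov index, and they turn $u_j$ into a disc in
$(M,L)$. Its Maslov index there is the same, because $TN=TL\oplus\R$ over
$z_*$. The connected sum of these discs and of the spheres is a class in
$\pi_2(M,L)$ with Maslov index $2$ and positive area. This is (b).

Now let $f$ be arbitrary. The map $f\times f$ preserves the orientation of
$L\times L$. By lemma \ref{seidel:suspension}, the case just treated applies
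to it. If (a) holds for $f\times f$, restrict to $\Gamma\times\{1\}$ to get
(a) for $f$. Otherwise (b) holds with an element $(g',g'')\neq(1,1)$ and a
class $(\beta',\beta'')$. A non-trivial one among $g'$ and $g''$, together
with the sum of $\beta'$ and $\beta''$ in $\pi_2(M,L)$, gives (b) for $f$.
\qed

\begin{remark}
In the case $w(g)=1$, the central element $o_\beta$ counts discs that cover
$D(A-a)$ once. These correspond to the sections of the fibration over the disc
in \cite[\S3.4]{HL}. This is the sense in which $o_\beta$ is the leading term
of a relative Seidel element. We do not claim, and do not need, that these
terms assemble into a homomorphism.
\end{remark}

\section{Consequences for $\Ham_L(M,\omega)$}\label{conseq}

Recall that a self-map of the aspherical manifold $L$ is homotopic to the
identity exactly when it induces an inner automorphism of $\Gamma$.

\medskip

{\it Proof of corollary \ref{intro:centreless}:}
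Alternative (b) is excluded. By (a), some representative $\alpha$ of $f_*$ is
the identity on a subgroup $\Gamma'$ of finite index, which we may take to be
normal. For $x\in\Gamma$ and $y\in\Gamma'$,
\[
\alpha(x)\,y\,\alpha(x)^{-1}=\alpha(xyx^{-1})=xyx^{-1}.
\]
So $x^{-1}\alpha(x)$ centralises $\Gamma'$. It is thus virtually central,
hence trivial. Therefore $\alpha={\rm id}$.

It remains to check the list. A virtually central element $g\neq1$ is central
in the fundamental group of a finite cover of $L$. In cases (1) and (2) the
manifold is aspherical, and such an element would give a Euclidean de Rham
factor in the universal cover \cite{LY}. There is no such factor. In case (3)
it would force $\chi(L)=0$, by Gottlieb's theorem \cite{Go}. In case (4) the
group $\Gamma$ is infinite by geometrisation, so $L$ is aspherical. A finite
cover with non-trivial centre would be Seifert fibred by the Seifert fibre
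space theorem, and then $L$ would be too; see \cite{AFW} for these facts.

In case (4), $L$ is Haken or hyperbolic. So a diffeomorphism homotopic to the
identity is isotopic to it \cite{Wa,GMT}. Conversely, an isotopy of $L$ lifts
to a Hamiltonian isotopy of $T^*L$, which can be cut off inside a Weinstein
neighbourhood.
\qed

\medskip

{\it Proof of corollary \ref{intro:tori}:}
Suppose that (a) holds, and let $p:L'\to L$ be the corresponding finite cover.
Then $f\circ p$ is homotopic to $p$. As $p_*$ is onto in rational homology,
$f$ acts trivially on $H_*(L;\Q)$. For a torus this means that
$f_*={\rm id}$ on $\Gamma$. This proves (1), and it proves (2) when (a) holds.
When (b) holds for a torus, a non-zero vector of $H_1(L;\Z)$ is fixed by a
power of $f_*$. This gives the eigenvalue in (2).
\qed

\medskip

The triviality of the monodromy extends to families. Consider a bundle over a
CW complex $B$ with fibre $M$ and structure group $\Ham_L(M,\omega)$. The
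copies of $L$ form a subbundle $\mathcal L\to B$. Whether the homology of
$\mathcal L$ is that of a product is the Lagrangian form of the splitting
problem for Hamiltonian fibrations; compare \cite{HLL}.

\begin{corollary}\label{conseq:families}
Let $L$ be as in corollary \ref{intro:centreless}.
\begin{enumerate}
\item Every such bundle $\mathcal L\to B$ is fibre homotopy equivalent to
$B\times L$.
\item The group $\Ham_L(M,\omega)$ is torsion-free.
\end{enumerate}
\end{corollary}

{\it Proof:}
The identity component of the monoid of self-equivalences of $L$ is
aspherical, and its fundamental group is the centre of $\Gamma$ \cite{Go}.
Here it is therefore weakly contractible. By corollary \ref{intro:centreless},
the structure group acts on $L$ through this component. This proves (1).

For (2), let $\varphi\in\Ham_L(M,\omega)$ have finite order. By Borel's
theorem \cite{CR}, a finite group acting effectively on a closed aspherical
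manifold with centreless fundamental group $\Gamma$ embeds in
${\rm Out}(\Gamma)$. So $\varphi$ fixes $L$ pointwise. At a point of $L$, its
differential is complex linear for an invariant compatible almost complex
structure, and it fixes a Lagrangian subspace. It is thus the identity. As
$\varphi$ is an isometry of an invariant metric and $M$ is connected,
$\varphi={\rm id}$.
\qed

\section{The role of the hypotheses}\label{sharp}

\subsection{A central element}

Alternative (b) already occurs for the equator in $S^2$, which is reversed by
a rotation. In higher dimensions it can come with monodromy that is far from
periodic, even modulo the centre. The example below combines Murphy's
$h$-principle \cite{Mu} with a standard way of making Lagrangian products with
a circle; compare \cite{ALP,Mo}.

\begin{prop}\label{sharp:flexible}
Let $\Sigma$ be a closed orientable surface of genus at least $2$. There is a
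subgroup $\mathcal G$ of index at most $2$ in $\pi_0{\rm Diff}(\Sigma)$ with
the following property. Every symplectic $6$-manifold contains a Lagrangian
$\Sigma\times S^1$ for which $f\times{\rm id}$ is a Hamiltonian monodromy
whenever $[f]\in\mathcal G$.
\end{prop}

{\it Proof:}
Give $\R^5$ the contact form $\alpha=dz-y_1dx_1-y_2dx_2$. A formal Legendrian
embedding of $\Sigma$ is a smooth embedding $e$ together with a homotopy of
bundle monomorphisms from $de$ to a Lagrangian monomorphism
$T\Sigma\to\ker\alpha\cong\C^2$. The latter amounts to a trivialisation of
$T\Sigma\otimes\C$. Let $\mathcal F$ be the set of formal isotopy classes for
which the determinant of this trivialisation is null-homotopic. The group
$\pi_0{\rm Diff}(\Sigma)$ acts on $\mathcal F$ by precomposition.

We claim that $\mathcal F$ has one or two elements. Trivialisations with
null-homotopic determinant exist, since $c_1(T\Sigma\otimes\C)=0$. Any two are
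homotopic, since $SU(2)$ is $2$-connected. Any two embeddings of $\Sigma$ in
$\R^5$ are isotopic, by Wu's unknotting theorem. Finally, monomorphisms
$T\Sigma\to\R^5$ are sections of a bundle whose fibre is homotopy equivalent
to the Stiefel manifold $V_{5,2}$. This fibre is $2$-connected and has
$\pi_3=\Z_2$. So the space of sections is connected and has fundamental group
$H^2(\Sigma;\Z_2)=\Z_2$. The claim follows.

Let $\mathcal G$ be the stabiliser of an element of $\mathcal F$. By
\cite{Mu}, every formal class contains a loose Legendrian embedding, and
formally isotopic loose Legendrian embeddings are Legendrian isotopic. Take a
loose $e$ in the chosen class. For $[f]\in\mathcal G$ there is then a path of
Legendrian embeddings $e_t$ from $e$ to $e\circ f$.

The symplectisation $(\R^5\times(0,\infty),d(r\alpha))$ is an open subset of
the standard $\R^6$. Put
\[
\iota_t(x,\vartheta)=\big(e_t(x)+\varepsilon\cos\vartheta\,\partial_z,\
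1+\varepsilon\sin\vartheta\big).
\]
Since $\partial_z$ is nowhere tangent to $e_t$, these maps are embeddings of
$\Sigma\times S^1$ for small $\varepsilon$. The form
$\iota_t^*(r\alpha)=(1+\varepsilon\sin\vartheta)\,d(\varepsilon\cos\vartheta)$
is closed and independent of $t$. So $\iota_t$ is an exact Lagrangian isotopy,
and $\iota_t=\varphi_t\circ\iota_0$ for a compactly supported Hamiltonian
isotopy $\varphi_t$. Its monodromy is $f\times{\rm id}$, because
$\iota_1=\iota_0\circ(f\times{\rm id})$.

The group $\mathcal G$ is finitely generated. Choose one $\varepsilon$ that
works for a finite set of generators. Then rescale $\R^6$ so that the finitely
many Hamiltonian isotopies are supported in a given Darboux chart. Hamiltonian
monodromies form a group that contains all diffeomorphisms isotopic to the
identity, so the proposition follows.
\qed

\subsection{Orientability}

\begin{remark}\label{sharp:nonorientable}
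Let $M$ be a toric blow-up of $\C P^2$ at three points and let $L$ be its real
locus. This is a non-orientable surface with $\chi(L)=-2$, so it has a
hyperbolic metric. The elements of order $2$ in the torus are Hamiltonian,
preserve $L$, and act non-trivially on it. By Borel's theorem their
restrictions to $L$ are not homotopic to the identity. So orientability cannot
be dropped from corollary \ref{intro:centreless}. In the proof it enters
through the parity of the Maslov indices in lemma \ref{floer:step}.
\end{remark}

\begin{thebibliography}{FOOO2}

\bibitem[Ab]{Ab} M. Abouzaid, \emph{Nearby Lagrangians with vanishing Maslov
class}, Invent. Math. 189 (2012).

\bibitem[AFW]{AFW} M. Aschenbrenner, S. Friedl and H. Wilton,
\emph{3-manifold groups}, European Mathematical Society, 2015.

\bibitem[ALP]{ALP} M. Audin, F. Lalonde and L. Polterovich, \emph{Symplectic
rigidity: Lagrangian submanifolds}, in Holomorphic curves in symplectic
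geometry, Birkh\"auser, 1994.

\bibitem[ASW]{ASW} M. Augustynowicz, J. Smith and J. Wornbard,
\emph{Homological Lagrangian monodromy for some monotone tori}, arXiv
preprint, 2022.

\bibitem[Au]{Au} D. Auroux, \emph{Mirror symmetry and T-duality in the
complement of an anticanonical divisor}, J. G\"okova Geom. Topol. 1 (2007).

\bibitem[Br]{Br} J. Brendel, \emph{Hamiltonian classification of toric fibres
and symmetric probes}, arXiv preprint, 2023.

\bibitem[BCL]{BCL} J. Brendel, J.-P. Chass\'e and R. Leclercq, \emph{The
Lagrangian flux-monodromy morphism}, arXiv:2607.13900.

\bibitem[CM]{CM} K. Cieliebak and K. Mohnke, \emph{Punctured holomorphic
curves and Lagrangian embeddings}, Invent. Math. 212 (2018).

\bibitem[CR]{CR} P. E. Conner and F. Raymond, \emph{Manifolds with few
periodic homeomorphisms}, Lecture Notes in Math. 299, Springer, 1972.

\bibitem[Da]{Da} M. Damian, \emph{Floer homology on the universal cover,
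Audin's conjecture and other constraints on Lagrangian submanifolds}, Comment.
Math. Helv. 87 (2012).

\bibitem[EP]{EP} Y. Eliashberg and L. Polterovich, \emph{The problem of
Lagrangian knots in four-manifolds}, in Geometric topology (Athens, GA, 1993),
AMS/IP, 1997.

\bibitem[Fu1]{Fu1} K. Fukaya, \emph{Application of Floer homology of
Lagrangian submanifolds to symplectic topology}, in Morse theoretic methods in
nonlinear analysis and in symplectic topology, Springer, 2006.

\bibitem[Fu2]{Fu2} K. Fukaya, \emph{Cyclic symmetry and adic convergence in
Lagrangian Floer theory}, Kyoto J. Math. 50 (2010).

\bibitem[FOOO1]{FOOO1} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono,
\emph{Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/IP,
2009.

\bibitem[FOOO2]{FOOO2} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono,
\emph{Kuranishi structures and virtual fundamental chains}, Springer, 2020.

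\bibitem[GMT]{GMT} D. Gabai, G. R. Meyerhoff and N. Thurston, \emph{Homotopy
hyperbolic 3-manifolds are hyperbolic}, Ann. of Math. 157 (2003).

\bibitem[Go]{Go} D. H. Gottlieb, \emph{A certain subgroup of the fundamental
group}, Amer. J. Math. 87 (1965).

\bibitem[HL]{HL} S. Hu and F. Lalonde, \emph{A relative Seidel morphism and
the Albers map}, Trans. Amer. Math. Soc. 362 (2010).

\bibitem[HLL]{HLL} S. Hu, F. Lalonde and R. Leclercq, \emph{Homological
Lagrangian monodromy}, Geom. Topol. 15 (2011).

\bibitem[Ir]{Ir} K. Irie, \emph{Chain level loop bracket and
pseudo-holomorphic disks}, J. Topol. 13 (2020).

\bibitem[LY]{LY} H. B. Lawson and S.-T. Yau, \emph{Compact manifolds of
nonpositive curvature}, J. Differential Geom. 7 (1972).

\bibitem[Mo]{Mo} K. Mohnke, \emph{Holomorphic disks and the chord conjecture},
Ann. of Math. 154 (2001).

\bibitem[Mu]{Mu} E. Murphy, \emph{Loose Legendrian embeddings in high
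dimensional contact manifolds}, arXiv:1201.2245.

\bibitem[Po]{Po} N. Porcelli, \emph{Families of relatively exact Lagrangians,
free loop spaces and generalised homology}, Selecta Math. 30 (2024).

\bibitem[Re]{Re} S. Rezchikov, \emph{Floer homology via twisted loop spaces},
arXiv preprint, 2019.

\bibitem[Wa]{Wa} F. Waldhausen, \emph{On irreducible 3-manifolds which are
sufficiently large}, Ann. of Math. 87 (1968).

\bibitem[Ya]{Ya} M.-L. Yau, \emph{Monodromy and isotopy of monotone Lagrangian
tori}, Math. Res. Lett. 16 (2009).

\end{thebibliography}

\end{document}
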